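\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\sC}{\mathsf C}
\newcommand{\sR}{\mathsf R}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\divo}{div}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Failure of monotonicity formulas for the $p$-Laplacian]{Spiralling blow-ups in obstacle problems and the failure of monotonicity formulas for the $p$-Laplace operator}
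\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the monotonicity formulas of Almgren and Weiss have, in general, no counterparts for the $p$-Laplace operator. In high dimensions, and for every $p\neq2$ close to $2$, we construct an entire $p$-harmonic function whose order of vanishing at the origin is strictly larger than its order of growth at infinity. Hence Hadamard's three spheres inequality fails with any constant, and no frequency function is monotone. In the same range, blow-ups of $p$-harmonic functions need be neither unique nor homogeneous. For the stationary and the evolutionary obstacle problem, in high dimensions and for $p$ in certain open subintervals of $(2,\infty)$, we construct solutions with analytic data whose intrinsic rescalings at a free boundary point rotate forever.
\end{abstract}

\maketitle

\section{Introduction}

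We study the behaviour at degenerate points of solutions to the obstacle problem
\begin{equation}\label{obs}
\max\{Hu,\psi-u\}=0,\qquad Hu\equiv\Delta_pu-u_t,\qquad \Delta_pu\equiv\divo(|Du|^{p-2}Du),
\end{equation}
and of its time-independent solutions off the contact set, the $p$-harmonic functions. Kim and Nystr\"om \cite{KN} proved, by blow-up arguments in intrinsic cylinders, that for $p>2$ solutions to \eqref{obs} inherit the $C^{1,\alpha}$ regularity of the obstacle below an implicit threshold, and they asked for the sharp threshold.

When $p=2$, sharp exponents and the fine structure of the free boundary are found in two steps. A monotonicity formula shows that blow-ups are homogeneous, and the homogeneous solutions are then classified. For $p\ne2$ the first step has been missing. \emph{The purpose of this paper is to show that this step is, in general, false}, both in the interior and at free boundary points.

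\subsection{Frequency and blow-ups in the interior}
Let $B_r\subset\R^n$ be the ball of radius $r$ centered at the origin, and let $M(r)\equiv\sup_{B_r}|u|$. If $u$ is harmonic and $m(r)$ is its $L^2$ mean on $\partial B_r$, then Almgren's frequency $rm'(r)/m(r)$ is nondecreasing. Equivalently, Hadamard's three spheres inequality
\begin{equation}\label{had}
m(\sqrt{r_1r_2})^2\le m(r_1)\,m(r_2)
\end{equation}
holds. In particular, the order of vanishing of $u$ at a point never exceeds its order of growth at infinity. By a blow-up of a $p$-harmonic function $u$ with $u(0)=0$ we mean a locally uniform limit of $u(r_jx)/M(r_j)$, where $r_j\to0$.

\subsection{Intrinsic blow-ups at free boundary points}
The simplest obstacle for which all contact points in \eqref{obs} are degenerate, and $H\psi<0$, is $\psi(x,t)\equiv t$. Let $p'\equiv p/(p-1)$. In the notation of \cite{KN}, the cylinders adapted to this obstacle are $Q_r(r^{1/(p-1)})=B_r\times(-r^{p'},r^{p'})$, and \eqref{obs} is invariant under
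$$
u_r(x,t)\equiv r^{-p'}u(rx,r^{p'}t).
$$
Limits of $u_{r_j}$, $r_j\to0$, are called intrinsic blow-ups. A function $u=U(x)+t$ solves \eqref{obs} whenever $U$ solves the stationary $p$-obstacle problem
\begin{equation}\label{pobs}
\Delta_pU=\chi_{\{U>0\}},\qquad U\ge0 .
\end{equation}
For $p=2$, Weiss \cite{We} found a functional $\mathcal W$ such that $\mathcal W(U_r)$ is nondecreasing in $r$, and constant only if $U$ is homogeneous. Moreover, for $p=2$ the blow-up at every free boundary point is unique \cite{Ca,Mo}.

\subsection{Main results}
Our first result concerns the frequency.

\begin{theorem}[Vanishing faster than growth]\label{thm:had}
There exist an integer $n_0$ and $\e_0>0$ such that the following holds whenever $n\ge n_0$ and $0<|p-2|<\e_0$. There are exponents $0<k_1<k_2$ and a $p$-harmonic function $u\not\equiv0$ in $\R^n$ such that
$$
|u(x)|\le\min\{|x|^{k_1},|x|^{k_2}\}\quad\text{for all }x\in\R^n.
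$$
\end{theorem}

For this function $M(r)M(1/r)\le r^{k_2-k_1}\to0$ as $r\to0$, so \eqref{had} cannot be rescued by a multiplicative constant. Nor can it be rescued by measuring the size of $u$ differently.

\begin{corollary}[No Almgren formula]\label{cor:alm}
Let $u$ be as in Theorem \ref{thm:had}, and let $m$ be any positive, locally absolutely continuous function on $(0,\infty)$ with $m(r)\le CM(Cr)$ for some constant $C$. Then $rm'(r)/m(r)$ is not nondecreasing.
\end{corollary}

Indeed, otherwise $\log m$ is a convex function of $\log r$, so that $m(r)\ge m(1)r^k$ for some $k$ and all $r>0$. Letting $r\to\infty$ and $r\to0$ gives $k_2\le k\le k_1$.

Our second result concerns free boundary points in the degenerate regime $p>2$.

\begin{theorem}[Spiralling at free boundary points]\label{thm:obs}
Let $\ell\ge7$ be an odd integer. For every sufficiently large $n$ there is a nonempty open interval $I\subset(2,\infty)$, with $\ell+\ell(\ell-2)/n$ as an endpoint, such that the following holds for every $p\in I$. There is a convex solution $U$ to \eqref{pobs} in $\R^n$ with $\{U=0\}=\{0\}$, which is not homogeneous and which satisfies
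\begin{equation}\label{spiral}
r^{-p'}U(rx)=U(R_{\beta\log r}\,x)\quad\text{for all }r>0,\ x\in\R^n .
\end{equation}
Here $\beta\neq0$, and $\{R_t\}$ is the group of rotations of a fixed two-dimensional plane.

Consequently, $u=U+t$ solves \eqref{obs} with $\psi=t$, its intrinsic blow-ups at the free boundary point $(0,0)$ form a circle of distinct solutions, and none of them is invariant under the intrinsic scaling.
\end{theorem}

By \eqref{spiral}, $U_r$ is periodic in $\log r$. Since a monotone periodic function is constant, we obtain the following.

\begin{corollary}[No Weiss formula]\label{cor:weiss}
Let $n$ and $p$ be as in Theorem \ref{thm:obs}. There is no real-valued functional $\mathcal W$ such that, for every solution $U$ to \eqref{pobs} in $\R^n$ with $0\in\partial\{U>0\}$, the function $r\mapsto\mathcal W(U_r)$ is monotone, and is constant only if $U$ is homogeneous. The same is true for \eqref{obs} with $\psi=t$.
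\end{corollary}

\begin{remark}
Nothing is assumed about the form, the continuity or the symmetries of $\mathcal W$. Note also that $U$ is as nondegenerate as one could ask for. It is comparable to $|x|^{p'}$, and its gradient vanishes only at the origin.
\end{remark}

Finally, the same phenomenon occurs without any obstacle.

\begin{theorem}[Spiralling in the interior]\label{thm:int}
There exist an integer $n_0$ and $\e_0>0$ such that, whenever $n\ge n_0$ and $0<|p-2|<\e_0$, there is a $p$-harmonic function in $\R^n$ which vanishes to finite order at the origin and has uncountably many blow-ups there, none of which is homogeneous.
\end{theorem}

\subsection{Proofs: following the solution across scales}
We regard $\tau=\log r$ as a time variable. For $p$ close to $2$, we construct entire $p$-harmonic functions which on each sphere $\partial B_r$ are close to a harmonic polynomial of a fixed degree. This polynomial moves slowly with $\tau$, along an explicit vector field $\cX$. We use symmetry to confine the motion to a two-dimensional space, and we compute $\cX$ there by taking the sum of many copies of a polynomial, in separate groups of variables.

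For a suitable family of quartic polynomials, we find an orbit along which the rate of growth changes in the direction forbidden by \eqref{had}. This gives Theorem \ref{thm:had}. For the other two theorems we use a polynomial whose symmetries single out a circle of rotated copies, but which has no mirror symmetry reversing that circle. Nothing then prevents a drift along the circle, and an explicit integral shows that the drift does occur. In Theorem \ref{thm:obs}, the role of $p=2$ is played by an exponent at which the radial solution to \eqref{pobs} bifurcates.

\subsection{Organization of the paper}
Section \ref{sec:lit} relates our results to earlier work, and Section \ref{sec:pre} collects the tools we quote. In Section \ref{sec:avg} we derive the motion across scales. Theorems \ref{thm:had}, \ref{thm:int} and \ref{thm:obs} are proved in Sections \ref{sec:had}, \ref{sec:chiral} and \ref{sec:obs}, respectively.

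\section{Review of the literature, our contribution and its limits}\label{sec:lit}

Optimal regularity in \eqref{obs} was studied in \cite{KMN,ALS,KN}. For \eqref{pobs}, optimal growth and porosity of the free boundary were proved in \cite{KKPS}, and finiteness of its Hausdorff measure, for $p>2$, in \cite{LS}. For the stationary problem with a smooth nonconstant obstacle, Figalli, Krummel and Ros-Oton \cite{FKR} found homogeneous solutions whose free boundaries have corners.

Almgren's formula \cite{Al} is the basis of the approach to unique continuation in \cite{GL}. Granlund and Marola \cite{GM} introduced a frequency function for the $p$-Laplace equation and derived unique continuation assuming that it is bounded. In the plane, critical points of $p$-harmonic functions are understood through the hodograph method \cite{Ar,IM}. In higher dimensions, homogeneous examples with an isolated critical point were recently constructed in \cite{KS}. The sharp interior exponent for $Hu=0$ is tied to the $C^{p'}$ conjecture \cite{LLYZ}, which has been proved for $p$ near $2$ \cite{LL} and for large $p$ \cite{MWZ}. We know of no earlier result which excludes a monotone frequency, or which exhibits a non-homogeneous or non-unique blow-up for the $p$-Laplace equation or for \eqref{pobs}.

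For many analytic variational problems, tangent objects with an isolated singularity are unique by Simon's theorem \cite{Si}. Non-uniqueness is known for harmonic maps into smooth targets \cite{Wh}, and spirals occur in other free boundary problems \cite{AK,TVZ}. In Theorem \ref{thm:obs} it occurs for a minimizer of a strictly convex, rotation invariant energy with constant coefficients.

Several of our tools come from elsewhere. Following a projection onto harmonic polynomials across scales is an idea of Andersson, Shahgholian and Weiss \cite{ASW}, and first order expansions in $p-2$ are central in \cite{LL}. The weighted spaces of Section \ref{sec:avg} are those of center manifold theory for elliptic equations \cite{Ki}. Section \ref{sec:obs} uses the method of Crandall and Rabinowitz \cite{CR}, and the principle that patterns without reflection symmetry generically drift, see \cite{Kr}. Genericity says nothing about one given equation, and the main work is to find examples where the relevant coefficients can be computed.

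\subsection{What is not proved}
Our dimensions are large and are not computed, and our ranges of $p$ are those stated above. The results rule out monotonicity formulas valid in all dimensions, but not a formula special to, say, $n=3$. They do not disprove unique continuation, and they do not determine the threshold asked for in \cite{KN}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
Throughout, $q\equiv p-2$ and $n\ge3$. We let
$$
\cN(u)\equiv\frac{D^2u\,Du\cdot Du}{|Du|^2}\quad\text{if }Du\ne0,\qquad\cN(u)\equiv0\quad\text{otherwise}.
$$
Then $|\cN(u)|\le|D^2u|$, and $\Delta_pu=|Du|^q(\Delta u+q\,\cN(u))$ where $Du\neq0$.

The gradient and the Laplacian on $S^{n-1}$ are denoted by $\nabla$ and $\Delta_S$, and $\langle f\rangle$ is the mean of $f$ over $S^{n-1}$. We let $\cH_\ell$ be the space of homogeneous harmonic polynomials of degree $\ell$, identified with their restrictions to $S^{n-1}$ and normed by $|h|\equiv\langle h^2\rangle^{1/2}$. The orthogonal projection onto $\cH_\ell$ is denoted by $\Pi$. If $G\subset O(n)$ is a group, then $\cH_\ell^G$ is the subspace of $G$-invariant elements. We set
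$$
\lambda\equiv\ell(\ell+n-2),\qquad c\equiv2\ell+n-2,\qquad\cX(h)\equiv\Pi\,\cN(h)\quad(h\in\cH_\ell).
$$
The vector field $\cX$ is $1$-homogeneous and commutes with $O(n)$, so it is tangent to $\cH_\ell^G$.

\subsection{Gaussian integrals}
By $\E$ we denote integration against the standard Gaussian measure. If $f$ is homogeneous of degree $2j$ on $\R^n$, then
\begin{equation}\label{gs}
\E f=n(n+2)\cdots(n+2j-2)\,\langle f\rangle .
\end{equation}
In particular,
\begin{equation}\label{XN}
\E[\cX(h)\,h']=c\,\E[\cN(h)\,h']\quad\text{for }h,h'\in\cH_\ell .
\end{equation}
If a polynomial $Y$ satisfies $\Delta Y-x\cdot DY=-\ell Y$, as elements of $\cH_\ell$ do, then
\begin{equation}\label{ibp}
\E[DY\cdot Df]=\ell\,\E[Yf]
\end{equation}
whenever $f$ and $Df$ have polynomial growth.

A symmetric $4$-tensor $T$ on $\R^d$ determines the form $P_T(y)\equiv T(y,y,y,y)$ and the Hermite polynomial $Y_T\equiv e^{-\Delta/2}P_T$, which satisfies \eqref{ibp} with $\ell=4$. Wick's formula \cite[Ch.~3]{Ja} states that
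\begin{equation}\label{wick}
\E[Y_{T_1}\cdots Y_{T_k}]=\sum_\Gamma\frac{24^k}{\prod_{i<j}m_{ij}!}\,\Gamma(T_1,\dots,T_k).
\end{equation}
The sum is over all $4$-regular multigraphs $\Gamma$ without loops on $\{1,\dots,k\}$, $m_{ij}$ is the number of edges joining $i$ and $j$, and $\Gamma(T_1,\dots,T_k)$ is the contraction of the tensors along the edges. Replacing a product $Y_{T_i}Y_{T_j}$ by $DY_{T_i}\cdot DY_{T_j}$ amounts to marking one edge between $i$ and $j$. It therefore multiplies each term by $m_{ij}$.

\subsection{Technical tools}
By \cite{JLM}, for $1<p<\infty$ weak solutions to $\Delta_pu=0$ coincide with viscosity solutions, where only test functions with nonzero gradient at the touching point are used. This yields the following.

\begin{lemma}\label{lem:jlm}
If $u\in C^1(\R^n)$ is $p$-harmonic in the open set $\{Du\neq0\}$, then $u$ is $p$-harmonic in $\R^n$.
\end{lemma}

If $u(x)=r^\ell v(\tau,\theta)$, where $x=r\theta$ and $r=e^\tau$, then
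$$
\Delta u=r^{\ell-2}\cL v,\qquad\cL\equiv\partial_\tau^2+c\,\partial_\tau+\Delta_S+\lambda .
$$
Let $X_0$ be the space of functions $F$ on $\R\times S^{n-1}$ with $e^{-|\tau|/2}F\in L^{2n}$, and let $X_2$ consist of the functions whose derivatives of order at most two belong to $X_0$. By the Sobolev embedding, a function $v\in X_2$ and its first derivatives are bounded by $Ce^{|\tau|/2}\|v\|_{X_2}$, and bounded subsets of $X_2$ are precompact in $C^1_{\rm loc}$.

\begin{lemma}\label{lem:lin}
There is a bounded operator $\mathcal R:X_0\to X_2$ such that, for $F\in X_0$ and $h\in\cH_\ell$, the function $v=h+\mathcal RF$ is the only solution in $X_2$ to $\cL v=F$, $\Pi v(0,\cdot)=h$.
\end{lemma}

\begin{proof}
The indicial roots of $\cL$ are the integers $j-\ell$ and $2-n-j-\ell$, $j\ge0$. Hence $\cL:e^{\gamma\tau}W^{2,2n}\to e^{\gamma\tau}L^{2n}$ is an isomorphism for $\gamma=\pm1/2$, see \cite{LM}. We solve separately for $F\chi_{\{\tau>0\}}$ and $F\chi_{\{\tau<0\}}$, add the solutions, and subtract the projection of the sum at $\tau=0$. This defines $\mathcal R$. Expansion in spherical harmonics shows that the kernel of $\cL$ in $X_2$ is $\cH_\ell$.
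\end{proof}

\section{The motion across scales}\label{sec:avg}

\begin{proposition}\label{prop:avg}
Let $\ell\ge2$ and $\eta>0$. There exist $q_0\equiv q_0(n,\ell,\eta)>0$ and $C\equiv C(n,\ell)$ such that the following holds if $|q|<q_0$. Given a group $G\subset O(n)$ and $h\in\cH_\ell^G\setminus\{0\}$, there is a $p$-harmonic function $u=r^\ell v(\tau,\theta)$ in $\R^n$ such that $A(\tau)\equiv\Pi v(\tau,\cdot)$ is a $C^1$ curve in $\cH_\ell^G\setminus\{0\}$, $A(0)=h$, and for all $\tau\in\R$,
\begin{align}
\|v(\tau+\cdot,\cdot)-A(\tau)\|_{X_2}&\le C|q|\,|A(\tau)|,\label{close}\\
|c\,A'(\tau)+q\,\cX(A(\tau))|&\le\eta\,|q|\,|A(\tau)|.\label{ode}
\end{align}
\end{proposition}

\begin{proof}
Write $\mathcal Dv\equiv r^{2-\ell}D^2(r^\ell v)$, so that $\mathcal D$ is bounded from $X_2$ to $X_0$.

\emph{Step 1: linear equations.} Let $E$ be a measurable matrix field with $|E|\le1$, and consider
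\begin{equation}\label{linE}
\cL v+q\,E:\mathcal Dv=0,\qquad v\in X_2 .
\end{equation}
By Lemma \ref{lem:lin}, this is equivalent to $v=A(0)-q\mathcal R(E:\mathcal Dv)$. Thus, for $|q|$ small, \eqref{linE} has exactly one solution with a prescribed value of $A(0)$, and it satisfies \eqref{close} at $\tau=0$. Translates of $v$ in $\tau$ belong to $X_2$ and solve equations of the same kind. Hence \eqref{close} holds for every $\tau$. In particular, $A$ never vanishes if $A(0)\neq0$.

\emph{Step 2: existence.} Let $\mathcal K$ be the set of $G$-invariant $v\in X_2$ with $A(0)=h$ and $\|v-h\|_{X_2}\le C|q||h|$. It is convex, and compact in $C^1_{\rm loc}$. Given $\delta>0$ and $\tilde v\in\mathcal K$, let $\tilde u\equiv r^\ell\tilde v$, and let $v$ solve \eqref{linE} with $A(0)=h$ and
$$
E=\frac{D\tilde u\otimes D\tilde u}{|D\tilde u|^2+\delta}.
$$
By the uniqueness in Step 1, the map $\tilde v\mapsto v$ takes $\mathcal K$ into itself and is continuous. The Schauder--Tychonoff theorem gives a fixed point $v_\delta$.

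Along a sequence $\delta\to0$, we have $v_\delta\to v\in\mathcal K$ in $C^1_{\rm loc}$ and weakly in $X_2$. Let $u\equiv r^\ell v$. Then $\Delta u+q\,\cN(u)=0$ a.e.\ in $\{Du\ne0\}$. The same holds in $\{Du=0\}$, since $D^2u=0$ a.e.\ there. So $v$ solves \eqref{linE} with $E=|Du|^{-2}Du\otimes Du\,\chi_{\{Du\ne0\}}$, and \eqref{close} holds. As $|u|+r|Du|\le Cr^{\ell-1/2}$ for $r\le1$, we have $u\in C^1(\R^n)$ and $Du(0)=0$. By Lemma \ref{lem:jlm}, $u$ is $p$-harmonic in $\R^n$.

\emph{Step 3: the equation for $A$.} Let $F\equiv E:\mathcal Dv$. Projecting \eqref{linE} gives $A''+cA'=-q\Pi F$. Since $|A'(\tau)|\le Ce^{|\tau|/2}$,
\begin{equation}\label{Aprime}
A'(\tau)=-q\int_{-\infty}^0e^{c\sigma}\,\Pi F(\tau+\sigma,\cdot)\,d\sigma .
\end{equation}
Suppose that \eqref{ode} fails along a sequence of such solutions $v_j$, with $q_j\to0$, $q_j\ne0$. After translating in $\tau$, normalizing, and passing to a subsequence, we may assume that it fails at $\tau=0$, that $|A_j(0)|=1$, and that $A_j(0)\to h_*$. By \eqref{close}, $v_j\to h_*$ in $X_2$. The gradient of the polynomial $h_*$ is nonzero a.e., so $E_j\to|Dh_*|^{-2}Dh_*\otimes Dh_*$ a.e. By dominated convergence, $F_j\to\cN(h_*)|_{S^{n-1}}$ in $X_0$, and likewise $\cX(A_j(0))\to\cX(h_*)$. Now \eqref{Aprime} gives $cA_j'(0)/q_j\to-\cX(h_*)$, a contradiction.
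\end{proof}

\section{Failure of the three spheres inequality}\label{sec:had}

In this section $\ell=4$, $n=10N$ with $N\ge2$, and $x=(x^1,\dots,x^N)$ with $x^i\in\R^{10}$. Let $G$ be generated by the permutations and sign changes of the coordinates within each block, together with the permutations of the blocks. The $G$-invariant quartic forms are spanned by $\sum_kx_k^4$, $\sum_i|x^i|^4$ and $|x|^4$.

Let $\sC$ and $\sR$ be the symmetric tensors on $\R^{10}$ with $P_{\sC}(y)=\sum y_k^4$ and $P_{\sR}(y)=3|y|^4$. For $T=a\sC+b\sR$ we have $\Delta P_T=12\nu|y|^2$, where $\nu\equiv a+12b$. Hence $\cH_4^G$ consists of the polynomials
$$
h_T(x)\equiv\sum_{i=1}^NP_T(x^i)-\frac{3\nu}{n+2}|x|^4,
$$
and we use $(a,b)$ as coordinates on $\cH_4^G$. Note that $Y_T=P_T-6\nu|y|^2+30\nu$.

\begin{proposition}\label{prop:field}
As $N\to\infty$, the field $\cX$ converges, locally uniformly in $\{b>0\}$, to $(\Lambda_1(t)a,\Lambda_2(t)b)$, where $t\equiv a/b$ and
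\begin{align}
\Lambda_2(t)&=96+\frac{24\,t\,(54-9t-15t^2-2t^3)}{(t^2+6t+36)^2},\label{L2}\\
\Lambda_2(t)-\Lambda_1(t)&=\frac{12\,(1296-756t-432t^2-87t^3-7t^4)}{(t^2+6t+36)^2}.\label{L21}
\end{align}
\end{proposition}

\subsection{The limit of many blocks}

\begin{lemma}\label{lem:clt}
Let $T,T'$ range in a compact subset of $\operatorname{span}\{\sC,\sR\}\setminus\{0\}$. Put $Y\equiv Y_T$, $Z\equiv Y_{T'}$, $s\equiv|DY|^2$ and $\mu\equiv\frac12DY\cdot Ds$. Then, uniformly as $N\to\infty$,
$$
\frac1N\E[h_Th_{T'}]\to\E[YZ],\qquad
\E[\cN(h_T)h_{T'}]\to\mathcal B(T,T')\equiv\frac{\E[Z\mu]}{\E s}-\frac{\E\mu\;\E[Zs]}{(\E s)^2}.
$$
\end{lemma}

\begin{proof}
In this proof $f=O(N^\gamma)$ means that $(\E|f|^k)^{1/k}\le C_kN^\gamma$ for every finite $k$. For a polynomial $f$ on $\R^{10}$ let $[f]\equiv N^{-1}\sum_if(x^i)$. The blocks are independent, so $[f]=\E f+O(N^{-1/2})$. Let
$$
h\equiv h_T,\qquad\tilde h\equiv N[Y],\qquad\vartheta\equiv12\nu\Big(\frac{|x|^2}{n+2}-1\Big)=O(N^{-1/2}).
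$$
Completing the square in $|x|^2$ gives $h=\tilde h+O(1)$. Since $\E Y=\E Z=0$, this proves the first assertion and shows that $x\cdot Dh=4h=O(N^{1/2})$. Moreover,
$$
Dh=D\tilde h-\vartheta x,\qquad D^2h=D^2\tilde h-\vartheta I-\frac{24\nu}{n+2}\,x\otimes x .
$$
It follows that, for some constants $c_1,c_2$ independent of $N$,
$$
\frac{|Dh|^2}N=[s]+c_1\vartheta+O(N^{-1}),\qquad\frac{D^2h\,Dh\cdot Dh}N=[\mu]+c_2\vartheta+O(N^{-1}).
$$
The set where $|Dh|^2<\frac N2\E s$ has Gaussian measure at most $C_kN^{-k}$ for every $k$, and on it we use $|\cN(h)|\le|D^2h|=O(N^{1/2})$. Off this set we expand the quotient. Thus
$$
\cN(h)=\frac{\E\mu}{\E s}+c_3\vartheta+\frac1{\E s}\Big[\mu-\frac{\E\mu}{\E s}\,s\Big]+O(N^{-1}).
$$
We multiply by $h_{T'}=O(N^{1/2})$ and integrate. The first two terms are radial, hence orthogonal to $h_{T'}$. The third is $O(N^{-1/2})$, so in its contribution $h_{T'}$ may be replaced by $N[Z]$. This gives $\mathcal B(T,T')$, up to an error of order $N^{-1/2}$.
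\end{proof}

\subsection{Proof of Proposition \ref{prop:field}}
We regard $4$-tensors as operators on symmetric matrices. We write $(T,T')$ for the Euclidean inner product, $\sym$ for the symmetrization in all four indices, and $T*T'\equiv\sym(TT')$. By \eqref{wick} and \eqref{ibp},
\begin{gather*}
\E[YZ]=24(T,T'),\qquad\E s=96|T|^2,\\
\E[Zs]=2\cdot12^3(T*T,T'),\qquad\E\mu=2\,\E[Ys]=4\cdot12^3(T*T,T).
\end{gather*}
A $4$-regular multigraph on four vertices is determined by $i=m_{12}=m_{34}$, $j=m_{13}=m_{24}$ and $k=m_{14}=m_{23}$, with $i+j+k=4$. Its value $\Gamma_{ijk}$ on $(T,T,T,T')$ is symmetric in $i,j,k$. Therefore
\begin{align*}
\E[Z\mu]&=\frac12\E[s\,(4YZ-DY\cdot DZ)]=\frac{24^4}2\sum_{i+j+k=4}\frac{i(4-i)}{(i!\,j!\,k!)^2}\Gamma_{ijk}\\
&=\frac{24^4}2\Big(\frac13\Gamma_{310}+\frac12\Gamma_{220}+\frac52\Gamma_{211}\Big).
\end{align*}
By symmetry, the contraction of $T$ with itself over three indices is a multiple of the identity. Hence $\Gamma_{310}=\frac1{10}|T|^2(T,T')$. Furthermore,
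$$
\Gamma_{220}=(\sym T^3,T'),\qquad\Gamma_{220}+2\Gamma_{211}=3(T*T,T*T')=3(T*(T*T),T').
$$
Since $c/N\to10$, \eqref{XN} and Lemma \ref{lem:clt} show that $\cX$ converges to the field $\cX_\infty$ defined by $24(\cX_\infty(T),T')=10\,\mathcal B(T,T')$. With $\sigma\equiv|T|^2/10$ and $\rho\equiv(T*T,T)/10$, this is
\begin{equation}\label{Xinf}
\cX_\infty(T)=24\,T+\frac{270\,T*(T*T)-54\sym T^3}{\sigma}-\frac{108\,\rho}{\sigma^2}\,T*T .
\end{equation}

The operator $\sC$ is the projection onto diagonal matrices, and $\sR=\mathsf J+2\,\mathrm{Id}$, where $\mathsf JB=(\operatorname{tr}B)I$. Thus $\sC^2=\sC$, $\sC\mathsf J=\mathsf J\sC=\mathsf J$, $\mathsf J^2=10\,\mathsf J$, and $\sym\mathsf J=\sym\mathrm{Id}=\sR/3$. It follows that
\begin{gather*}
\sC*\sC=\sC,\qquad\sC*\sR=2\sC+\tfrac13\sR,\qquad\sR*\sR=6\sR,\\
|\sC|^2=10,\qquad(\sC,\sR)=30,\qquad|\sR|^2=360 .
\end{gather*}
By homogeneity we may take $T=t\sC+\sR$. Then $\sigma=t^2+6t+36$, $\rho=t^3+9t^2+54t+216$, and
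\begin{align*}
T*T&=t(t+4)\,\sC+\tfrac23(t+9)\,\sR,\\
T*(T*T)&=t(t^2+\tfrac{22}3t+20)\,\sC+(\tfrac59t^2+\tfrac{22}3t+36)\,\sR,\\
\sym T^3&=t(t^2+6t+12)\,\sC+(t^2+14t+60)\,\sR .
\end{align*}
Inserting this into \eqref{Xinf}, we find
\begin{align*}
\sigma^2(\Lambda_1-24)&=(216t^2+1656t+4752)\sigma-108(t+4)\rho\\
&=108t^4+1548t^3+12744t^2+41472t+77760,\\
\sigma^2(\Lambda_2-24)&=(96t^2+1224t+6480)\sigma-72(t+9)\rho\\
&=24t^4+504t^3+7560t^2+32400t+93312 .
\end{align*}
Since $\sigma^2=t^4+12t^3+108t^2+432t+1296$, \eqref{L2} and \eqref{L21} follow.\qed

\subsection{Proof of Theorem \ref{thm:had}}
Let $f(t)\equiv t(\Lambda_2(t)-\Lambda_1(t))$. By \eqref{L21}, $f(t)$ has the sign of $t$ on $[-\frac12,\frac12]$, and $f(\frac43)<0$. The polynomial $54-9t-15t^2-2t^3$ is decreasing for $t>0$ and positive at $t=\frac43$. So by \eqref{L2} there exist $\delta>0$ and $t_1\in(0,\frac12)$ such that
$$
\Lambda_2\ge96+5\delta\quad\text{on }[\tfrac12,\tfrac43],\qquad\Lambda_2\le96+\delta\quad\text{on }[-t_1,t_1].
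$$
Fix $\eta_1>0$ smaller than $\delta$, $|f(\frac43)|$ and $\min_{t_1\le|t|\le1/2}|f(t)|$.

Let $u$ be given by Proposition \ref{prop:avg}, with $q\neq0$ and $A(0)=(\frac12,1)$. We write $A=(a,b)$ and $t=a/b$, and let a dot denote differentiation with respect to $\xi\equiv q\tau/c$. We first fix $N$ large, and then take $\eta$ and $|q|$ small. By \eqref{ode}, Proposition \ref{prop:field} and homogeneity,
$$
|\dot t-f(t)|\le\eta_1,\qquad|\dot b/b+\Lambda_2(t)|\le\eta_1,
$$
as long as $b>0$ and $|t|\le2$. By the second inequality, $b$ stays positive while $|t|\le2$.

We have $\dot t>0$ when $t=\frac12$ and $\dot t<0$ when $t=\frac43$. Hence $t\in[\frac12,\frac43]$, and $\dot b/b\le-(96+4\delta)$, for all $\xi\ge0$. When $t_1\le|t|\le\frac12$, $\dot t$ has the sign of $t$ and is bounded away from zero. So, as $\xi$ decreases from $0$, $t$ enters $[-t_1,t_1]$ and remains there. From then on $\dot b/b\ge-(96+2\delta)$. Altogether,
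$$
|A|\le Cb\le C\exp\big(-(96+3\delta)\xi-\delta|\xi|\big)\quad\text{for all }\xi\in\R.
$$
By \eqref{close}, $|u|\le Cr^4|A(\log r)|$. Thus, whatever the sign of $q$,
$$
|u|\le Cr^ke^{-\gamma|\log r|},\qquad k\equiv4-\frac{(96+3\delta)q}c,\qquad\gamma\equiv\frac{\delta|q|}c>0 .
$$
After dividing $u$ by $C$, this is the assertion for $n=n_0\equiv10N$, with $k_1=k-\gamma$ and $k_2=k+\gamma$. For $n>n_0$ we extend $u$ to be independent of the additional variables.\qed

\section{A chiral harmonic polynomial}\label{sec:chiral}

Let $\ell\ge7$ be odd, so that $m\equiv\ell-5$ is even. We identify $\R^8$ with the set of $(z_0,z_1,z_2,\zeta)\in\mathbb C^4$, each complex coordinate being of the form $(y_1+iy_2)/\sqrt2$. Then $\E|z_j|^{2k}=k!$, and $Df\cdot Dg=\sum(\partial f\,\bar\partial g+\bar\partial f\,\partial g)$. Indices are taken modulo $3$, and $\varsigma\equiv e^{2\pi i/3}$. We define the harmonic polynomials
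$$
M_j\equiv z_j^4z_{j+1},\qquad Q\equiv\sum_{j=0}^2\varsigma^j(M_j+\bar M_j),\qquad P\equiv\zeta^mQ,\qquad Y\equiv\re P .
$$
Let $R_t(z,\zeta)\equiv(z,e^{it/m}\zeta)$ and $\Omega f\equiv\frac d{dt}f\circ R_t|_{t=0}$. We write $\dot Y\equiv\Omega Y=-\im P$. With $\epsilon\equiv e^{2\pi i/13}$, let $\Sigma\subset O(8)$ be the finite group generated by the five maps which send $(z,\zeta)$ to
\begin{gather*}
(-z,e^{\pi i/m}\zeta),\qquad(e^{2\pi i/5}z,\zeta),\qquad(\epsilon z_0,\epsilon^9z_1,\epsilon^3z_2,\zeta),\\
(\bar z,\zeta),\qquad(z_1,z_2,z_0,e^{2\pi i/(3m)}\zeta).
\end{gather*}
These maps commute with $R_t$ and leave $P$ invariant.

\subsection{Symmetry}

\begin{lemma}\label{lem:inv}
Every real, homogeneous, $\Sigma$-invariant polynomial of odd degree at most $\ell$ belongs to $\operatorname{span}\{Y,\dot Y\}$.
\end{lemma}

\begin{proof}
Each monomial $z^\alpha\bar z^{\alpha'}\zeta^k\bar\zeta^{k'}$ of such a polynomial is invariant under the first three generators. By the first, $k-k'$ is a multiple of the even number $m$. Hence $|\alpha|+|\alpha'|$ is odd, and then $(k-k')/m$ is odd. By the second, $|\alpha|-|\alpha'|$ is an odd multiple of $5$. As the degree is at most $m+5$, the monomial is $z^\alpha$ or $\bar z^\alpha$, with $|\alpha|=5$, times $\zeta^m$ or $\bar\zeta^m$.

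By the third generator, $\alpha_0+9\alpha_1+3\alpha_2\equiv0$, that is, $4\alpha_1+\alpha_2\equiv4$, modulo $13$. So $(\alpha_1,\alpha_2)$ is $(1,0)$, $(4,1)$ or $(0,4)$, and $z^\alpha$ is one of the $M_j$. The last two generators leave only the combinations of $P$ and $\bar P$.
\end{proof}

\subsection{Chirality}
The following integral would vanish if some orthogonal map fixed $Y$ and reversed the sign of $\dot Y$.

\begin{lemma}\label{lem:J}
We have $\E[Y\dot Y|DY|^2]=0$, while $J\equiv\E[Y\dot Y|DY|^4]\neq0$.
\end{lemma}

\begin{proof}
Let $B\equiv DQ\cdot DQ$, without complex conjugation. We have
\begin{gather*}
Y\dot Y=-\tfrac12\im(\zeta^{2m}Q^2),\\
2|DY|^2=m^2|\zeta|^{2m-2}|Q|^2+|\zeta|^{2m}|DQ|^2+\re(\zeta^{2m}B).
\end{gather*}
Applying \eqref{ibp} to $\bar Q$, with $f=Q^2\bar Q$ and $f=Q^3\bar Q^2$, we see that $\E[Q^2\bar B]$ and $\E[|Q|^2Q^2\bar B]$ are real. Averaging over $\arg\zeta$ now gives the first assertion, and
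$$
J=-\tfrac18(3m)!\,K,\qquad K\equiv\im\E[\,|DQ|^2Q^2\bar B\,].
$$
Write $Q=F+\bar G$, where $F\equiv\sum\varsigma^jM_j$ and $G\equiv\sum\varsigma^{-j}M_j$. We denote $\partial/\partial z_a$ by a subscript and sum over repeated subscripts. Then $B=2F_a\bar G_a$ and $|DQ|^2=F_b\bar F_b+G_b\bar G_b$. Averaging over $z\mapsto e^{i\varphi}z$ replaces $Q^2$ by $2F\bar G$. The substitution $z\mapsto\bar z$ preserves $F\bar G$ and $B$, and it exchanges the two terms of $|DQ|^2$. Hence
$$
K=8\im\E\big[F\,G_aF_b\;\overline{G\,F_aF_b}\,\big].
$$
Let $t_j\equiv|z_j|^2$ and $w_j\equiv1/t_j$. Then $(M_j)_a\overline{(M_k)_a}=c_{jk}M_j\bar M_k$, where
$$
c_{jj}=16w_j+w_{j+1},\qquad c_{j,j+1}=c_{j+1,j}=4w_{j+1}.
$$
We expand the six factors, in the order written, with indices $i,j,k,i',j',k'$. The exponent vectors of $M_0,M_1,M_2$ are linearly independent, so only terms where $(i',j',k')$ is a rearrangement of $(i,j,k)$ contribute. For these the power of $\varsigma$ is $i-j+k+i'-j'-k'\equiv j-i'$. Thus
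$$
K=8\sum\im(\varsigma^{j-i'})\;\E\big[\,|M_iM_jM_k|^2c_{jj'}c_{kk'}\big].
$$
Terms with $i=j=k$ vanish. The terms with $i,j,k$ distinct have the common weight $|M_0M_1M_2|^2$. For $j=0$ they add up to a multiple of $c_{00}(c_{11}-c_{22})+c_{01}^2-c_{02}^2$, and the cyclic sum of this expression is zero.

It remains to consider the multisets $\{0,0,e\}$, $e=1,2$, and their cyclic shifts. The terms with $(j,i')=(e,0)$ give $c_{0e}^2+c_{00}c_{ee}$. Those with $(j,i')=(0,e)$ give $c_{00}(c_{00}+c_{0e})$, with the opposite sign. Therefore
$$
K=12\sqrt3\,(K_1-K_2),\qquad K_e\equiv\E\big[|M_0|^4|M_e|^2\big(c_{0e}^2+c_{00}(c_{ee}-c_{00}-c_{0e})\big)\big].
$$
Using $\E t_j^k=k!$ and independence, we compute
\begin{align*}
K_1&=\E\big[t_0^8t_1^6t_2\,(27w_1^2+160w_0w_1+16w_0w_2+w_1w_2-256w_0^2)\big]\\
&=8!\,6!\,\Big(\frac{27}{30}+\frac{160}{48}+\frac{16}8+\frac16-\frac{256}{56}\Big)=53084160,\\
K_2&=\E\big[t_0^9t_1^2t_2^4\,(256w_0w_2+16w_1w_2-288w_0^2-35w_0w_1-w_1^2)\big]\\
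&=9!\,2!\,4!\,\Big(\frac{256}{36}+\frac{16}8-\frac{288}{72}-\frac{35}{18}-\frac12\Big)=46448640 .
\end{align*}
Hence $K\neq0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:int}}
Let $\ell=7$, $n=8N$, and $x=(x^1,\dots,x^N)$ with $x^i\in\R^8$. Let $G$ be generated by $\Sigma^N$ and the permutations of the blocks, and let $R_t$ act on all blocks simultaneously. A $\Sigma^N$-invariant form of degree $\ell$ is a sum of products of invariant forms of the separate blocks, and in each product some factor has odd degree. By Lemma \ref{lem:inv}, $\cH_\ell^G$ is spanned by $h\equiv\sum_iY(x^i)$ and $\Omega h$. The group $R_t$ acts on this plane by rotations and commutes with $\cX$. So, after identifying the plane with $\mathbb C$, we have $\cX(A)=\Lambda A$ for some $\Lambda\in\mathbb C$. By \eqref{XN}, $\im\Lambda$ is a nonzero multiple of $\E[\cN(h)\,\Omega h]$.

We claim that $\im\Lambda\neq0$ for large $N$. Let $s\equiv|DY|^2$, $\mu\equiv\frac12DY\cdot Ds$ and $\varphi(t)\equiv\E e^{-ts}$. We have $\cN(h)=\sum\mu(x^i)/\sum s(x^i)$. Since $\dot Y$ is odd and $s$ is even,
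$$
\E[\cN(h)\,\Omega h]=N\int_0^\infty\Psi(t)\,\varphi(t)^{N-1}dt,\qquad\Psi(t)\equiv\E[\dot Y\mu\,e^{-ts}].
$$
Here $\int_0^\infty|\Psi|\,dt\le\E[|\dot Y||D^2Y|]<\infty$. Note that $\mu e^{-ts}=-\frac1{2t}DY\cdot De^{-ts}$, that $2DY\cdot D\dot Y=\Omega s$, and that derivatives along $\Omega$ have mean zero. Thus \eqref{ibp} and Lemma \ref{lem:J} give
$$
\Psi(t)=-\frac\ell{2t}\,\E[Y\dot Ye^{-ts}]=-\frac{\ell J}4\,t+O(t^2)\quad\text{as }t\to0 .
$$
So $\Psi$ has a strict sign on some interval $(0,t_0)$. The integral over this interval is at least a positive constant times $\varphi(t_0/2)^{N-1}$ in absolute value, and the remaining integral is at most $C\varphi(t_0)^{N-1}$. As $\varphi$ is strictly decreasing, the claim follows.

Fix such an $N$, and let $u$ be given by Proposition \ref{prop:avg} with $\eta\equiv|\im\Lambda|/2$ and $q\ne0$. By \eqref{ode}, $|A'|\le C|q||A|$, and
\begin{equation}\label{arg}
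|(\arg A)'|\ge\eta|q|/c\quad\text{on }\R .
\end{equation}
By \eqref{close} and the maximum principle, $M(r)$ is comparable to $r^\ell|A(\log r)|$. Hence $u$ vanishes to finite order, and by \eqref{close} its rescalings are precompact. For any blow-up, the associated curve $A_0$ is a locally uniform limit of normalized translates of $A$. It does not vanish, and by \eqref{arg} its argument is strictly monotone. So the blow-up is not homogeneous. Also by \eqref{arg}, every value of $\arg A_0(0)$ occurs for some blow-up. This proves the theorem for $n=8N$, and larger dimensions follow by adding variables.\qed

\section{Analysis at contact points}\label{sec:obs}

We keep the notation $\ell$, $Y$, $\Sigma$, $R_t$, $\Omega$ of Section \ref{sec:chiral}. Let $n>8$, let $\Sigma$ and $R_t$ act on the first eight coordinates of $\R^n$, and let $G\equiv\Sigma\times O(n-8)$. By Lemma \ref{lem:inv}, $\cH_\ell^G=\operatorname{span}\{Y,\dot Y\}$.

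\subsection{Bifurcation from the radial solution}
We seek a solution to $\Delta_pU=1$ in $\R^n\setminus\{0\}$ of the form
\begin{equation}\label{ansatz}
U=\frac{n^{-1/(p-1)}}{p'}\,e^{p'\Phi},\qquad\Phi(\tau,\theta)\equiv\tau+g(R_{\beta\tau}\theta),
\end{equation}
where $g$ is a $G$-invariant function on $S^{n-1}$ and $\beta\in\R$. If bars denote the operators on the cylinder $\R\times S^{n-1}$, then the equation reads
\begin{equation}\label{cyl}
\overline{\divo}\big(|\bar\nabla\Phi|^q\bar\nabla\Phi\big)+|\bar\nabla\Phi|^q\big(p|\bar\nabla\Phi|^2+(n-p)\Phi_\tau\big)-n\,e^{-p(\Phi-\tau)}=0 .
\end{equation}
By invariance it suffices to solve \eqref{cyl} at $\tau=0$, where $\Phi_\tau=1+\beta\Omega g$. Dividing by $|\bar\nabla\Phi|^q$, we obtain an equation $\mathcal F(g,p,\beta)=0$. For small $g$ and $\beta$, $\mathcal F$ is a real analytic map between the $G$-invariant subspaces of $C^{2,1/2}(S^{n-1})$ and $C^{0,1/2}(S^{n-1})$. It satisfies $\mathcal F(0,p,\beta)=0$ and
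$$
\partial_g\mathcal F(0,p,\beta)=\Delta_S+np+(p+n(p-1))\beta\,\Omega+(p-1)\beta^2\Omega^2 .
$$
Let $p_0\equiv\lambda/n=\ell+\ell(\ell-2)/n$. Consider the analytic equation $\e^{-1}\mathcal F(\e(Y+\phi),p,\beta)=0$, where $\Pi\phi=0$. At $\e=0$ it has the solution $(\phi,p,\beta)=(0,p_0,0)$. Its derivative with respect to these unknowns,
$$
(\phi,p_1,\beta_1)\mapsto(\Delta_S+\lambda)\phi+np_1Y+(p_0+n(p_0-1))\beta_1\dot Y,
$$
is an isomorphism by Schauder theory and the Fredholm alternative. The implicit function theorem gives an analytic curve of solutions
\begin{equation}\label{branch}
g=\e Y+\e^2Z+O(\e^3),\qquad p=p_0+p_2\e^2+O(\e^3),\qquad\beta=O(\e^2),
\end{equation}
with $\Pi Z=0$. The terms of first order in $p$ and $\beta$ vanish, because expressions quadratic in $Y$ are even and hence orthogonal to $\cH_\ell$.

In the coefficients of the expansions below, $p$ and $q$ are evaluated at $p_0$. Let $\gamma\equiv2p+nq$ and $s\equiv|\nabla Y|^2$. Up to terms of fourth order in $g$,
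\begin{equation}\label{taylor}
\begin{aligned}
\mathcal F(g,p_0,0)={}&(\Delta_S+\lambda)g+\frac\gamma2|\nabla g|^2-\frac{\lambda p}2g^2\\
&+q\nabla^2g(\nabla g,\nabla g)+\frac{\lambda p^2}6g^3-\frac{\lambda q}2g|\nabla g|^2 .
\end{aligned}
\end{equation}
Since $(\Delta_S+\lambda)Y^2=2s-\lambda Y^2$, the terms of order $\e^2$ give
\begin{equation}\label{Z}
Z=-\frac\gamma4Y^2-\frac{\lambda nq}4W,
\end{equation}
where $W$ is the even solution to $(\Delta_S+\lambda)W=Y^2$.

\subsection{Dependence on the dimension}\label{sec:rat}
We will not compute $W$. Instead we use that our coefficients are rational functions of $n$, and we look at their poles at $n=0$.

On polynomials in the first eight coordinates $y$, we have $\nabla f\cdot\nabla\tilde f=Df\cdot D\tilde f-(y\cdot Df)(y\cdot D\tilde f)$, which does not involve $n$. Also, $\Delta_Sf=\Delta f-j(j+n-2)f$ if $f$ is homogeneous of degree $j$. Thus $\Delta_S+\lambda$ acts on the even polynomials of degree at most $2\ell$ as a triangular matrix, with diagonal entries $(\ell-j)(\ell+j+n-2)$, $j$ even. As $\ell$ is odd, these do not vanish at $n=0$. We conclude the following.
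\begin{itemize}
\item[(a)] $W$ is a polynomial in $y$ whose coefficients are rational in $n$ and regular at $n=0$.
\item[(b)] By \eqref{gs}, the spherical mean of any polynomial with such coefficients is rational in $n$, with at most a simple pole at $n=0$.
\item[(c)] $\lambda$ and $nq=\lambda-2n$ are polynomials in $n$, whereas $q$ and $\gamma$ have simple poles at $n=0$.
\end{itemize}

\begin{lemma}\label{lem:beta}
For all large $n$, the function $\beta$ in \eqref{branch} is not identically zero.
\end{lemma}

\begin{proof}
Suppose that $\beta\equiv0$, and write $S\equiv|\nabla g|^2$. Then \eqref{cyl} becomes
$$
\divo\big((1+S)^{q/2}\nabla g\big)+(n+pS)(1+S)^{q/2}=n\,e^{-pg}\quad\text{on }S^{n-1},
$$
where for the moment $p$, $q$ and $\gamma$ are evaluated at $p(\e)$. We multiply by $e^{\gamma g}\Omega g$ and integrate by parts, using that $\Omega$ is a Killing field. This gives $\langle e^{\gamma g}\,\Theta(S)\,\Omega g\rangle=0$, where, by the choice of $\gamma$,
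\begin{align*}
\Theta(S)&\equiv(1+S)^{q/2}\Big(n+pS+\frac\gamma p(1+S)-\gamma S\Big)\\
&=\Big(n+\frac\gamma p\Big)(1+S)^{q/2}\Big(1-\frac q2S\Big)=\Big(n+\frac\gamma p\Big)\Big(1-\frac{pq}8S^2+O(S^3)\Big).
\end{align*}
Since $\langle e^{\gamma g}\Omega g\rangle=0$, it follows that $\langle e^{\gamma g}S^2\,\Omega g\rangle=O(\e^7)$. The coefficient of $\e^6$ must therefore vanish. It equals $\gamma\mathcal J+\mathcal T(Z)$, where
$$
\mathcal J\equiv\langle Y\dot Ys^2\rangle,\qquad\mathcal T(f)\equiv\langle s^2\,\Omega f+4s\,\dot Y\,\nabla Y\cdot\nabla f\rangle .
$$
As $\mathcal T(Y^2)=10\mathcal J$, \eqref{Z} yields
\begin{equation}\label{obstr}
6\gamma\,\mathcal J+\lambda nq\,\mathcal T(W)=0 .
\end{equation}

We have $\langle Y^5\dot Y\rangle=0$, and
$$
0=\langle\Omega(Y^4s)\rangle=4\langle Y^3\dot Ys\rangle+\tfrac25\langle\nabla Y^5\cdot\nabla\dot Y\rangle=4\langle Y^3\dot Ys\rangle .
$$
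Since $|DY|^2=s+\ell^2Y^2$ on the sphere, \eqref{gs} now gives
$$
\mathcal J=\langle Y\dot Y|DY|^4\rangle=\frac J{n(n+2)\cdots(n+6\ell-6)} .
$$
By Lemma \ref{lem:J} and (c), the first term in \eqref{obstr} has a double pole at $n=0$. By (a)--(c), the second has at most a simple pole. Hence the left-hand side of \eqref{obstr} is a nonzero rational function of $n$, and \eqref{obstr} can hold for only finitely many $n$.
\end{proof}

\begin{lemma}\label{lem:p2}
For all large $n$, we have $p_2\ne0$ in \eqref{branch}.
\end{lemma}

\begin{proof}
We pair the terms of order $\e^3$ in $\mathcal F=0$ with $Y$. The only such term containing $\beta$ is a multiple of $\dot Y$, which is orthogonal to $Y$. By \eqref{taylor},
$$
np_2\langle Y^2\rangle+\Big\langle\gamma Y\nabla Y\cdot\nabla Z-\lambda pY^2Z+\frac q2Y\nabla Y\cdot\nabla s+\frac{\lambda p^2}6Y^4-\frac{\lambda q}2Y^2s\Big\rangle=0 .
$$
We use \eqref{Z}, together with the identities $\langle Y\nabla Y\cdot\nabla f\rangle=\langle(\lambda Y^2-s)f\rangle$, $\langle Y^2s\rangle=\frac\lambda3\langle Y^4\rangle$ and $\langle(2s-\lambda Y^2)W\rangle=\langle Y^4\rangle$. The result is
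\begin{equation}\label{p2}
np_2\langle Y^2\rangle=\frac q2\Big\langle s^2+\frac{\lambda^2}3Y^4\Big\rangle+\frac{\lambda(nq)^2}{24}\langle Y^4+3\lambda WY^2\rangle .
\end{equation}
The last term has at most a simple pole at $n=0$. By \eqref{gs}, $\langle Y^4\rangle$ has a simple pole there, and
$$
\frac{\langle s^2+\frac{\lambda^2}3Y^4\rangle}{\langle Y^4\rangle}=(n+4\ell-4)(n+4\ell-2)\frac{\E|DY|^4}{\E Y^4}-\frac23\ell^2\lambda-\ell^4+\frac{\lambda^2}3 .
$$
By \eqref{ibp}, $\E[Y^2|DY|^2]=\frac\ell3\E Y^4$. Hence $\E|DY|^4\ge\frac{\ell^2}9\E Y^4$, by the Cauchy--Schwarz inequality. So at $n=0$, where $\lambda=\ell(\ell-2)$, the right-hand side of the last display is at least
$$
\frac{8\ell^2}9(\ell-1)(2\ell-1)-\frac{4\ell^2}3(\ell^2-1)=\frac{4\ell^2}9(\ell-1)(\ell-5)>0 .
$$
Thus the right-hand side of \eqref{p2} has a double pole at $n=0$, and it vanishes for only finitely many $n$.
\end{proof}

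\subsection{Proof of Theorem \ref{thm:obs}}
Let $n$ be so large that Lemmas \ref{lem:beta} and \ref{lem:p2} apply. By analyticity there is $\e_1>0$ such that $\beta(\e)\ne0$ and $p(\e)$ is strictly monotone for $0<\e<\e_1$. We let $I\equiv p((0,\e_1))$ and define $U$ by \eqref{ansatz}, with $U(0)\equiv0$.

Then $U\in C^1(\R^n)$ is positive and satisfies $\Delta_pU=1$ off the origin. As $|DU|^{p-1}\le C|x|$, the equation holds weakly in $\R^n$, so $U$ solves \eqref{pobs}. Identity \eqref{spiral} is immediate from \eqref{ansatz}. As $\e\to0$, $D^2U$ converges uniformly on $S^{n-1}$ to the Hessian of a positive multiple of $|x|^{p'}$. After decreasing $\e_1$, \eqref{spiral} therefore shows that $D^2U>0$ off the origin, and $U$ is convex. Since $\Pi g=\e Y$ is not invariant under $\{R_t\}$ and $\beta\ne0$, $U$ is not homogeneous.

Finally, $u=U+t$ satisfies $Hu=0$ and $u\ge t$, with equality exactly on $\{x=0\}$, so it solves \eqref{obs}. By \eqref{spiral}, its intrinsic blow-ups at $(0,0)$ are precisely the functions $U\circ R_\sigma+t$, $\sigma\in\R$. These form a circle, and none of them is invariant under scaling.\qed

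\end{document}
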